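\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{hyperref}

\newcommand\FF{{\mathbb F}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\cF{\mathcal{F}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Splits and disconnected flip graphs of hypersimplices and cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the triangulations of the $n$-dimensional cube are not connected by flips if $n\geq 8$.
The same holds for the hypersimplex $\Delta(d,n)$ with $2\leq d\leq n-2$, apart from finitely many possible exceptions.
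The examples are explicit and unimodular. They arise by refining splits on a complex of small faces and coning over the resulting cells.
Moreover, we obtain doubly exponential lower bounds on the number of components.
As a further consequence, all but finitely many $3$-connected matroids have a matroid polytope with a disconnected flip graph.
\end{abstract}
\maketitle

\section{Introduction}
\noindent
A large family of combinatorial objects is often explored by small local changes.
For the triangulations of a polytope these changes are the \emph{flips}.
In a convex polygon a flip exchanges one diagonal for another.
The triangulations that use only the vertices of a given polytope are the nodes of its \emph{flip graph}, and the flips are the edges.
We refer to the monograph \cite{DRS10} by De Loera, Rambau and Santos for the general theory.

By the work of Gel'fand, Kapranov and Zelevinsky \cite{GKZ94} the regular triangulations are the vertices of the secondary polytope, and adjacent vertices differ by a flip.
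So they all lie in one component of the flip graph, the \emph{regular component}.
Santos discovered that there can be further components \cite{San00}, even for polytopes of dimension five \cite{San05}.
His examples were built for this purpose.
Whether the same happens for classical families, such as products of simplices and cubes, is a long-standing question; see \cite{San06,DRS10,Pou13}.
It matters for computations, since an enumeration by flips as in \cite{JJK18} finds only one component. It also matters for the geometry of toric Hilbert schemes \cite{MT02,San05}.

Liu \cite{Liu18} settled the question for products of two simplices. He showed by a probabilistic argument that the flip graph of $\Delta_4\times\Delta_N$ is disconnected for large $N$.
The $4$-cube has non-regular triangulations \cite{DL96}, but Pournin \cite{Pou13} proved with the help of a computer that its flip graph is connected.
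The \emph{hypersimplex} $\Delta(d,n)$ is the convex hull of the $0/1$-vectors of length $n$ with $d$ ones.
Its triangulations have been studied in \cite{Sta77,DST95,LP07}, and computationally in \cite{CJK24}; see \cite{Ram26} for an enumeration method that avoids flips.
To our knowledge the question has remained open for all cubes of dimension at least five, and no hypersimplex with a disconnected flip graph has been known.
Liu's theorem does not apply here, as $\Delta_4\times\Delta_N$ is a face neither of a cube nor of a hypersimplex.

The purpose of this paper is to answer the question for both families.
Our construction for hypersimplices is related to Schr\"oter's analysis \cite{Sch19} of the multi-splits of hypersimplices, which builds on \cite{HJ08,Her11}.
He reads off a multi-split in a vertex figure, which is a product of simplices, after showing that the additional points in that vertex figure are negligible. He then recovers it by coning over the cells, and he encodes it by a cyclic order.
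We use this vertex figure for triangulations, and two further steps resemble his.
The vertex figure yields an obstruction to flips, and cyclic orders yield triangulations of small faces.
Coning extends them to the whole polytope, even if the cyclic order changes from face to face.
We combine this with an idea of Santos \cite{San05}, who encodes the diagonals in a prism by an orientation in which no single edge can be reversed.

There are three main results.
After preparations in Section~\ref{sec:flips}, we show in Section~\ref{sec:hypersimplex} that the flip graph of $\Delta(d,n)$ is disconnected if $2\leq d\leq n-2$ and $\max(d,n-d)\geq 17$ (Theorem~\ref{thm:hypersimplex}).
In Section~\ref{sec:cube} we prove that the flip graph of the $n$-cube is disconnected for all $n\geq 8$ (Theorem~\ref{thm:cube}).
Both constructions can be checked by hand.
In Section~\ref{sec:matroids} we combine them to treat all sufficiently large $3$-connected matroids (Theorem~\ref{thm:matroids}).
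There we also bound the number of components from below and draw a conclusion for toric Hilbert schemes.

\section{Flips, faces and cones}\label{sec:flips}
\noindent
In this section we collect the tools that are common to both constructions.
Our goal is to reduce the problem to triangulations of a few small faces.

Let $P$ be a polytope with vertex set $V$.
We regard a triangulation $T$ of $P$ as a simplicial complex on $V$.
For each face $F$ of $P$ the simplices of $T$ that lie in $F$ form a triangulation $T|F$ of $F$. It is regular if $T$ is regular.
A triangulation of a lattice polytope is \emph{unimodular} if each simplex is an affine basis of the lattice points in its affine hull.

A \emph{circuit} is a minimal affinely dependent set $Z\subseteq V$.
It has a unique partition into two sets $Z^+$ and $Z^-$ whose convex hulls meet, and they meet in a relative interior point of both.
Each part has at least two elements, because $V$ is in convex position.
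Let $T^+$ be the complex of subsets of $Z$ that do not contain $Z^+$, and define $T^-$ likewise.
Suppose that a triangulation $T$ contains $T^+$ and that all maximal simplices of $T^+$ have the same link $L$ in $T$.
Then replacing the join $T^+*L$ by $T^-*L$ gives another triangulation; see \cite[Section 4.4]{DRS10}. This operation is a \emph{flip}.
We write $c(P)$ for the number of components of the flip graph. This number is an affine invariant.

\begin{lemma}\label{lem:flip}
Let $T'$ arise from $T$ by a flip. Then at most one edge of $T$ is missing in $T'$.
Moreover, for each face $F$ of $P$ the triangulations $T|F$ and $T'|F$ are equal or differ by a flip.
\end{lemma}
\begin{proof}
Every simplex that disappears contains $Z^-$, and every simplex that appears contains $Z^+$.
Since $Z^-$ has at least two elements, the only edge that can disappear is $Z^-$ itself.

A face that contains one of the two parts contains a relative interior point of the convex hull of the other, and hence all of $Z$.
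Thus $T|F=T'|F$ unless $Z\subseteq F$.
If $Z\subseteq F$, then the maximal simplices of $T^+$ have the common link $L|F$ in $T|F$, and $T'|F$ is the result of the corresponding flip.
\end{proof}

For $X\subseteq V$ let $\cF(X)$ be the set of those faces of $P$ whose vertices all belong to $X$.
A \emph{triangulation of $\cF(X)$} consists of a triangulation $T_F$ of each $F\in\cF(X)$, such that $T_F|G=T_G$ for all faces $G$ of $F$.
The next statement is a relative version of the well-known pulling construction.

\begin{proposition}\label{prop:extend}
Every triangulation of $\cF(X)$ extends to a triangulation $T$ of $P$.
If $P$ is a cube or a hypersimplex and all $T_F$ are unimodular, then $T$ can be chosen unimodular.
\end{proposition}
\begin{proof}
Fix a linear order on $V\setminus X$.
We define $T_G$ for the faces $G\notin\cF(X)$ by induction on the dimension, keeping the compatibility with restrictions.
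Let $v$ be the first vertex of $G$ outside $X$.
The pyramids with apex $v$ over the faces of $G$ that avoid $v$ subdivide $G$.
These faces are already triangulated compatibly. We let $T_G$ be the cone with apex $v$ over the union of their triangulations.

Let $G'$ be a proper face of $G$.
If $v\notin G'$, then $T_G|G'=T_{G'}$ by construction.
If $v\in G'$, then $v$ is also the first vertex of $G'$ outside $X$.
In this case both $T_G|G'$ and $T_{G'}$ are the cone with apex $v$ over the triangulated faces of $G'$ that avoid $v$.
This completes the induction, and we put $T=T_P$.

In a cube or a hypersimplex each facet of $G$ is cut out by an equation $x_i=0$ or $x_i=1$.
So $v$ has lattice distance one from each facet that avoids it, and coning preserves unimodularity.
\end{proof}

For $X=\emptyset$ this construction gives the \emph{pulling triangulations}, which are regular \cite[Section 4.3]{DRS10}.

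\begin{corollary}\label{cor:faces}
Let $F_1,\ldots,F_m$ be pairwise disjoint faces of $P$, such that no edge of $P$ joins two of them. Then $c(P)\geq c(F_1)\cdots c(F_m)$.
In particular, $c(P)\geq c(F)$ for each face $F$.
\end{corollary}
\begin{proof}
Let $X$ consist of the vertices of $F_1,\ldots,F_m$.
The graph of a face is connected, so each face in $\cF(X)$ lies in a single $F_i$.
By Proposition~\ref{prop:extend} any choice of triangulations of the $F_i$ extends to a triangulation $T$ of $P$.
By Lemma~\ref{lem:flip} the component of $T|F_i$ depends only on the component of $T$.
\end{proof}

\begin{example}\label{ex:diagonals}
A square has two diagonals and an octahedron has three. In both cases they share their midpoint.
Any three vertices of the square, and any four vertices of the octahedron, include an opposite pair.
Hence a triangulation of $P$ contains exactly one diagonal of each square face and of each octahedral face.
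\end{example}

We call a non-empty set $E$ of diagonals of square or octahedral faces \emph{locked} if no triangulation of $P$ contains all but exactly one of the members of $E$.

\begin{lemma}\label{lem:locked}
The triangulations that contain a locked set $E$ form a union of components of the flip graph. The regular component is not among them.
\end{lemma}
\begin{proof}
The first claim follows from Lemma~\ref{lem:flip}.
For the second, take a member of $E$ and a vertex $w$ of its square or octahedron that is not an endpoint.
A pulling triangulation with first vertex $w$ is regular and uses the diagonal through $w$. So it does not contain $E$.
\end{proof}

All our locked sets rest on the classical obstruction of the twisted prism.
We denote the vertices of a prism $F\times[0,1]$ by $v^0=(v,0)$ and $v^1=(v,1)$.

\begin{lemma}\label{lem:prism}
Let $F$ be a triangle or a square with vertices $v_1,\ldots,v_k$ in cyclic order, where indices are read modulo $k$.
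No triangulation of $F\times[0,1]$ contains all $k$ diagonals $\{v_i^0,v_{i+1}^1\}$.
\end{lemma}
\begin{proof}
Assume that $T$ contains them. Then it contains none of the diagonals $\{v_{i+1}^0,v_i^1\}$.
Each triangle of $T$ in the bottom facet lies in a tetrahedron whose fourth vertex is some $v_j^1$.
It follows that $v_{j+1}^0$ is not a vertex of that triangle.
For $k=3$ this is impossible.

For $k=4$ we may assume that the bottom triangles are $v_1^0v_2^0v_3^0$ and $v_3^0v_4^0v_1^0$.
The first forces $j=3$ and the second forces $j=1$.
Hence $T$ contains the edges $\{v_1^0,v_3^1\}$ and $\{v_3^0,v_1^1\}$.
They have the same midpoint, a contradiction.
\end{proof}

\section{Splits and flips in the hypersimplex}\label{sec:hypersimplex}
\noindent
In this section we construct a locked set in a second hypersimplex.
We write $ab$ for the vertex $e_a+e_b$ of $\Delta(2,n)$. For $K\subseteq[n]$ let $\Delta(2,K)$ be the face spanned by the vertices $ab$ with $a,b\in K$.
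Each face of $\Delta(2,n)$ is of this form, or it satisfies an equation $x_a=1$ and is a unimodular simplex.
If $Q$ has four elements, then $\Delta(2,Q)$ is an octahedron. Its diagonals are the three partitions of $Q$ into two pairs.

Let $I\subseteq K$ be such that $I$ and $K\setminus I$ have at least two elements each.
The hyperplane $\sum_{i\in I}x_i=1$ defines a \emph{split} of $\Delta(2,K)$, that is, a subdivision with two maximal cells.
These cells are polytopes of nested matroids, and their common cell is the product of the simplices on $I$ and on $K\setminus I$; see \cite{HJ08,Sch19}.
For $I=\{r,s\}$ the common cell is the vertex figure of $rs$.

The segments from $rs$ to the non-adjacent vertices $xy$ pass through the centers of the squares in this vertex figure.
These centers are the additional points that are shown to be negligible in \cite{Sch19}.
An arbitrary triangulation may use such segments, but prescribed diagonals can exclude them.

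\begin{lemma}\label{lem:figure}
Let $r,s,x,y,z\in[n]$ be distinct. No triangulation of $\Delta(2,n)$ contains all three diagonals
\[
\{xr,ys\},\quad \{yr,zs\},\quad \{zr,xs\}\enspace .
\]
\end{lemma}
\begin{proof}
Assume the contrary, and let $T$ be the restriction to the face $\Delta(2,\{r,s,x,y,z\})$.
Consider the split with $I=\{r,s\}$.
The vertex $rs$ lies strictly on one side of its hyperplane, and $xy$, $yz$, $zx$ lie strictly on the other side. The remaining six vertices span the common cell, a triangular prism.

By Example~\ref{ex:diagonals} the three given diagonals exclude the edges $\{rs,xy\}$, $\{rs,yz\}$ and $\{rs,zx\}$.
So no simplex of $T$ has vertices strictly on both sides. Hence $T$ refines the split and induces a triangulation of the common cell.
This triangulation contradicts Lemma~\ref{lem:prism}, with $v_1^0=xr$, $v_2^0=yr$, $v_3^0=zr$ and $v_1^1=xs$, $v_2^1=ys$, $v_3^1=zs$.
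\end{proof}

Now let $K$ be linearly ordered, and let $T_K$ be the common refinement of the splits of $\Delta(2,K)$ for which $I$ is an interval.
This is the standard unimodular triangulation of the hypersimplex \cite{Sta77,DST95,LP07}.
The intervals of a subset $K'\subseteq K$ are its intersections with the intervals of $K$. Hence $T_K$ restricts to $T_{K'}$ on $\Delta(2,K')$.

\begin{example}\label{ex:crossing}
Let $Q=\{p<q<r<s\}$. The two splits of the octahedron $\Delta(2,Q)$ are given by $x_p+x_q=1$ and $x_q+x_r=1$.
They meet in the diagonal
\[
\delta(Q)=\{pr,qs\}\enspace ,
\]
which is therefore an edge of $T_Q$.
If the four elements are placed on a circle, then $\delta(Q)$ is the pair of crossing chords. So it depends only on the cyclic order.
The elements cut the circle into four \emph{gaps} $(p,q)$, $(q,r)$, $(r,s)$ and $(s,p)$.
\end{example}

\begin{lemma}\label{lem:gap}
Let $p,m,q,r,s$ be five elements in this cyclic order.
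A triangulation that contains $\delta(\{p,m,r,s\})$ and $\delta(\{m,q,r,s\})$ does not contain $\{ps,qr\}$.
\end{lemma}
\begin{proof}
The first two diagonals are $\{pr,ms\}$ and $\{mr,qs\}$. Apply Lemma~\ref{lem:figure} with $(x,y,z)=(p,m,q)$.
\end{proof}

By cyclic symmetry, a fifth element in the gap $(p,q)$ or $(r,s)$ excludes the diagonal $\{ps,qr\}$ in this way. A fifth element in the gap $(q,r)$ or $(s,p)$ excludes $\{pq,rs\}$.
A single cyclic order on $[n]$ cannot supply such elements for all quadruples. Therefore we let the order vary.

Let $\Gamma$ be an orientation of a simple graph on $[n]$ without directed triangles.
Then each clique of $\Gamma$ is linearly ordered by the arcs.
We call $\Gamma$ \emph{saturated} if it has a $4$-clique, and every $4$-clique $Q$ lies in two $5$-cliques whose fifth elements fall into neighboring gaps of $Q$.

\begin{proposition}\label{prop:saturated}
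If $\Gamma$ is saturated, then the diagonals $\delta(Q)$ of its $4$-cliques form a locked set $E_\Gamma$. This set is contained in a unimodular triangulation of $\Delta(2,n)$.
\end{proposition}
\begin{proof}
Let $X$ be the set of vertices $ab$ such that $a$ and $b$ are adjacent in $\Gamma$.
Each face in $\cF(X)$ is a simplex or equals $\Delta(2,K)$ for a clique $K$.
So the triangulations $T_K$, together with these simplices, form a unimodular triangulation of $\cF(X)$.
It contains $E_\Gamma$, and it extends to $\Delta(2,n)$ by Proposition~\ref{prop:extend}.

Now let $T$ be a triangulation that contains all members of $E_\Gamma$, except possibly $\delta(Q)$.
Apply Lemma~\ref{lem:gap} to each of the two $5$-cliques in the definition of saturation.
The diagonals in its hypothesis belong to $4$-cliques other than $Q$, so they are edges of $T$.
As the two gaps are neighbors, both diagonals of $\Delta(2,Q)$ other than $\delta(Q)$ are excluded.
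By Example~\ref{ex:diagonals} we have $\delta(Q)\in T$.
\end{proof}

It remains to find a saturated graph.
Let $A=\ZZ/15\ZZ$, $B=\ZZ/4\ZZ$ and $S=\{1,2,4,8\}\subseteq A$. The set $S$ is closed under multiplication by $2$, and by its inverse $8$.
Let $\Gamma_{19}$ be the graph on the disjoint union of $A$ and $B$ with the arcs
\[
a\to a+t,\qquad b\to b+1,\qquad a\to b \qquad\text{for } a\in A,\ t\in S,\ b\in B\enspace .
\]

\begin{lemma}\label{lem:19}
The graph $\Gamma_{19}$ has no directed triangle and is saturated.
\end{lemma}
\begin{proof}
The set $-S=\{7,11,13,14\}$ is disjoint from $S$.
The sum of two equal elements of $S$ lies in $S$. The sums of two distinct elements are $3,5,6,9,10,12$, and these lie neither in $S$ nor in $-S$.
Hence the triangles in $A$ are the sets $\{a<a+t<a+2t\}$ with $t\in S$, and none of them is directed.
A $4$-clique in $A$ would be a progression with $t,3t\in S$, which does not exist.
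There is no triangle in $B$, and no arc leads from $B$ to $A$.
So there is no directed triangle, and there are two kinds of $4$-cliques.

The first kind is $\{a<a+t<b<b+1\}$.
The element $a+8t$ extends this clique and lies between $a$ and $a+t$, because $8t\in S$ and $8t+8t=t$.
The element $a+2t$ extends it as well, and lies between $a+t$ and $b$.

The second kind is $\{a<a+t<a+2t<b\}$.
The element $b-1$ extends it and lies between $a+2t$ and $b$.
The element $b+1$ extends it and comes last, so it lies in the gap $(b,a)$.

In both cases the two gaps are neighbors.
\end{proof}

We are ready for our first main result.

\begin{theorem}\label{thm:hypersimplex}
Let $2\leq d\leq n-2$ and $\max(d,n-d)\geq 17$.
Then the flip graph of $\Delta(d,n)$ has at least three components, and there is a unimodular triangulation outside the regular component.
In particular, this holds for all $2\leq d\leq n-2$ if $n\geq 33$.
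\end{theorem}
\begin{proof}
Consider $\Delta(2,19)$ first.
By Lemma~\ref{lem:19} and Proposition~\ref{prop:saturated} the set $E=E_{\Gamma_{19}}$ is locked and lies in a unimodular triangulation.
The same is true for its image $E'$ under the permutation that fixes $A$ pointwise and maps $b\in B$ to $-b$.
This permutation reverses the arcs in $B$. So $E$ and $E'$ choose different diagonals for each $4$-clique of the first kind, and no triangulation contains both sets.
By Lemma~\ref{lem:locked} there are at least two components besides the regular one.

In general we may assume $n-d\geq 17$, since $\Delta(d,n)$ is lattice isomorphic to $\Delta(n-d,n)$.
Setting $d-2$ coordinates to one and $n-d-17$ coordinates to zero gives a face $F\cong\Delta(2,19)$.
Corollary~\ref{cor:faces} yields three components.
By Proposition~\ref{prop:extend} a unimodular triangulation of $F$ that contains $E$ extends to a unimodular triangulation of $\Delta(d,n)$.
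The extension is not in the regular component, since otherwise its restriction would be in the regular component of $F$ by Lemma~\ref{lem:flip}.
\end{proof}

\section{Flips in the cube}\label{sec:cube}
\noindent
The $n$-cube is the common cell of a multi-split of $\Delta(n,2n)$; see \cite{Sch19}. Its squares take over the role of the octahedra.
We follow the plan of the previous section, with the square prism of Lemma~\ref{lem:prism} in place of the triangular one.
We view the $8$-cube as a prism over the $7$-cube and, as in \cite{San05}, encode the diagonal $\{u^0,v^1\}$ by an arc $u\to v$.

Let $\FF_8$ be the field with eight elements, generated by $\alpha$ with $\alpha^3=\alpha+1$.
The trace $\Tr(t)=t+t^2+t^4$ is an $\FF_2$-linear map onto $\FF_2$ with $\Tr(1)=1$. Its kernel is
\[
H=\{0,\alpha,\alpha^2,\alpha^4\}\enspace .
\]
The seven two-dimensional $\FF_2$-subspaces of $\FF_8$ are the sets $sH$ with $s\neq 0$.

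We label the coordinates of the $7$-cube by the non-zero elements of $\FF_8$. For a vertex $u$ we put
\[
\sigma(u)=\sum_{j\neq 0}u_j\, j\ \in\FF_8\enspace .
\]
Moving along an edge in direction $j$ adds $j$ to $\sigma(u)$, and hence changes the value $\Tr(\sigma(u)/j)$.
We orient this edge away from the endpoint $u$ with
\[
\Tr\bigl(\sigma(u)/j\bigr)=1\enspace .
\]
Let $X$ be the set of the $112$ vertices with $\sigma(u)\neq 0$. This is the complement of the Hamming code.
A \emph{block} is a three-dimensional face in $\cF(X)$.

\begin{lemma}\label{lem:blocks}
The blocks have the following properties.
\begin{enumerate}
\item Each face in $\cF(X)$ lies in a block, and two distinct blocks share at most an edge.
\item Each block has two opposite vertices that are sources in the block. Its other six vertices form a directed hexagon.
\item For each arc $u\to v$ with $u,v\in X$ there is a square in $\cF(X)$ whose other three edges form a directed path $u\to a\to b\to v$.
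\end{enumerate}
\end{lemma}
\begin{proof}
Consider a face with a vertex $u$ and with the set of directions $J$. On this face $\sigma$ takes exactly the values in $\sigma(u)+\operatorname{span}(J)$.
So the face belongs to $\cF(X)$ if and only if $\sigma(u)\notin\operatorname{span}(J)$.
In that case some subspace $sH$ contains $J$ and avoids $\sigma(u)$.
The face at $u$ with the three directions $sH\setminus\{0\}$ is then a block that contains the given face.
In particular, every block has such a set of directions, and any two of them determine the third. This proves (1).

On a block with directions $sH\setminus\{0\}$ the map $\sigma$ takes the four values in $s+sH$.
The three directions add up to zero, so each value is taken at a pair of opposite vertices.
Table~\ref{tab:trace} lists the outgoing edges.
The two vertices with $\sigma=s$ are sources in the block.
The other six span a hexagon, and each of them has exactly one outgoing edge in the block.
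That edge cannot end in a source, so the hexagon is directed. This proves (2).

Finally, let $u\in X$ and $s=\sigma(u)$.
Four edges of the $7$-cube leave $u$, because four elements of $\FF_8$ have trace one. Their directions are $s$ and the three elements of $sH\setminus\{0\}$.
The direction $s$ leads out of $X$.
Hence any arc $u\to v$ within $X$ lies in a block in which $u$ is a source.
Let $a\to b\to v$ be the last two steps of its hexagon before $v$.
Every second vertex of the hexagon is a neighbor of $u$. So $u\to a$, and $u,a,b,v$ is the required square.
\end{proof}

\begin{table}[t]
\centering
\caption{The values $\Tr(\sigma/j)$ on a block with directions $sH\setminus\{0\}$.}
\label{tab:trace}
\begin{tabular}{lccc}
\toprule
 & $j=s\alpha$ & $j=s\alpha^2$ & $j=s\alpha^4$\\
\midrule
$\sigma=s$ & 1 & 1 & 1\\
$\sigma=s(1+\alpha)=s\alpha^3$ & 0 & 0 & 1\\
$\sigma=s(1+\alpha^2)=s\alpha^6$ & 1 & 0 & 0\\
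$\sigma=s(1+\alpha^4)=s\alpha^5$ & 0 & 1 & 0\\
\bottomrule
\end{tabular}
\end{table}

In the $8$-cube we now consider the set of diagonals
\[
E=\bigl\{\{u^0,v^1\}\ \big|\ u\to v \text{ and } u,v\in X\bigr\}\enspace .
\]

\begin{proposition}\label{prop:cube}
The set $E$ is locked, and it is contained in a unimodular triangulation of the $8$-cube.
\end{proposition}
\begin{proof}
Suppose that a triangulation contains all members of $E$ except $\{u^0,v^1\}$.
Then it contains the other diagonal $\{v^0,u^1\}$ of that square.
With $a$ and $b$ from Lemma~\ref{lem:blocks}(3) it also contains $\{u^0,a^1\}$, $\{a^0,b^1\}$ and $\{b^0,v^1\}$.
Its restriction to the prism over the square $u,a,b,v$ contradicts Lemma~\ref{lem:prism}. So $E$ is locked.

To construct the triangulation, name the two sources of each block $p$ and $p'$, in either order.
The six tetrahedra $\conv(p,p',h,h')$, one for each arc $h\to h'$ of the hexagon, form the standard unimodular triangulation of the block.
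Order the vertices of such a tetrahedron by
\[
p<p'<h<h'\enspace .
\]
Within a block these orders agree on common faces. On the edges of the $7$-cube they agree with our orientation.
Since distinct blocks share at most an edge, we obtain a triangulation of $\cF(X)$ with compatible linear orders on its simplices.

For each of these simplices $w_0<\dots<w_k$ we triangulate the prism over it by the staircase simplices
\[
\{w_0^0,\ldots,w_i^0,\,w_i^1,\ldots,w_k^1\},\qquad 0\leq i\leq k\enspace .
\]
These simplices are unimodular. On the prism over a face they induce the staircase triangulation of the induced order, so the pieces fit together.
Each face in $\cF(X\times\{0,1\})$ is a face of the prism over a block.
Hence we have a unimodular triangulation of $\cF(X\times\{0,1\})$.
It contains $\{u^0,v^1\}$ for every arc $u\to v$ within $X$, and it extends to the $8$-cube by Proposition~\ref{prop:extend}.
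\end{proof}

This gives our second main result.

\begin{theorem}\label{thm:cube}
For $n\geq 8$ the flip graph of the $n$-cube has at least three components, and there is a unimodular triangulation outside the regular component.
\end{theorem}
\begin{proof}
Let $n=8$. The reflection that exchanges the bottom and the top of the prism replaces each member of $E$ by the other diagonal of its square.
So $E$ and its mirror image are locked sets, each of which lies in a unimodular triangulation, and no triangulation contains both.
The claim follows from Lemma~\ref{lem:locked}.
For $n>8$ the $8$-cube is a face, and we conclude as in the proof of Theorem~\ref{thm:hypersimplex}.
\end{proof}

\section{Matroid polytopes and the number of components}\label{sec:matroids}
\noindent
By Corollary~\ref{cor:faces} the two examples affect every polytope that has one of them as a face.
In this section we apply this to matroids, and afterwards to many faces at once. We use the terminology of \cite{Oxl11}.

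The \emph{matroid polytope} $P(M)$ is the convex hull of the characteristic vectors of the bases of $M$.
The polytope of a minor is affinely isomorphic to a face of $P(M)$, and direct sums correspond to products.
The uniform matroid $U_{d,n}$ has the polytope $\Delta(d,n)$. The direct sum $D_k$ of $k$ copies of $U_{1,2}$ has the $k$-cube as its polytope.
Hence the flip graph of $P(M)$ is disconnected as soon as $M$ has a minor $U_{2,19}$, $U_{17,19}$ or $D_8$.

\begin{example}
Every maximal cell of a $k$-split of a hypersimplex is the polytope of a nested matroid. It has the common cell as a face, and this is a product of $k$ hypersimplices of positive dimension \cite{Sch19}.
For $k\geq 8$ the common cell has a face that is a product of eight edges. So each maximal cell has a disconnected flip graph.
\end{example}

We need the following theorem of Ding, Oporowski, Oxley and Vertigan.
In it a \emph{spike} of rank $k$ is a matroid of rank $k$ that is the union of $k$ three-point lines through a common point, the tip, such that any $k-1$ of the lines are spanning.

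\begin{proposition}[\cite{DOOV97}]\label{prop:unavoidable}
For each $k\geq 3$ there is a number $N$ such that every $3$-connected matroid with at least $N$ elements has one of the following minors:
$U_{2,k+2}$, $U_{k,k+2}$, $M(K_{3,k})$, $M^*(K_{3,k})$, or a wheel, a whirl or a spike of rank $k$.
\end{proposition}

\begin{theorem}\label{thm:matroids}
Up to isomorphism there are only finitely many $3$-connected matroids whose matroid polytope has a connected flip graph.
\end{theorem}
\begin{proof}
Apply Proposition~\ref{prop:unavoidable} with $k=17$.
The two uniform matroids are covered by Theorem~\ref{thm:hypersimplex}.
By Theorem~\ref{thm:cube} it suffices to find the minor $D_8$ in each of the other cases.

In $K_{3,17}$ contract the three edges at a vertex of degree three. This leaves a direct sum of $16$ copies of $U_{1,3}$, which has the minor $D_8$.
Since $D_8$ is self-dual, it is also a minor of $M^*(K_{3,17})$.

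The wheel contains eight triangles that share only the hub. Restricting to them and contracting one edge in each gives $D_8$.
The same works in the whirl, because wheel and whirl agree after the deletion of a rim element.

In a spike contract the tip and delete one of the lines. What remains consists of $16$ parallel pairs and has rank $16$, so it is $D_{16}$.
\end{proof}

Next we count components.

\begin{proposition}\label{prop:count}
For $n\geq 9$ the flip graph of the $n$-cube has at least $3^{2^{n-9}}$ components.
For $n\geq 20$ and $2\leq d\leq n-17$ the flip graph of $\Delta(d,n)$ has at least $3^m$ components, where
\[
m=\left\lceil \frac{1}{n-19}\binom{n-19}{d-2}\right\rceil\enspace .
\]
\end{proposition}
\begin{proof}
In the cube take the $2^{n-9}$ faces $[0,1]^8\times\{w\}$, where $w\in\{0,1\}^{n-8}$ has even weight. They are pairwise disjoint, and no edge joins two of them.

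For the hypersimplex we use the codes of Graham and Sloane \cite{GS80}.
Sort the $(d-2)$-subsets of $\{1,\ldots,n-19\}$ by their sum modulo $n-19$.
Some class has at least $m$ members, and two members of one class have a symmetric difference of size at least four.
Fixing the first $n-19$ coordinates to the characteristic vector of a member gives a face isomorphic to $\Delta(2,19)$.
Again these faces are pairwise disjoint, and no edge joins two of them.

Both bounds now follow from Corollary~\ref{cor:faces} and Theorems~\ref{thm:hypersimplex} and~\ref{thm:cube}.
\end{proof}

Santos \cite{San05} showed, based on work of Maclagan and Thomas \cite{MT02}, that the toric Hilbert scheme of a lattice point configuration is disconnected if the configuration has a unimodular triangulation outside the regular component.
Our two constructions therefore have the following consequence.

\begin{corollary}
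The toric Hilbert scheme of the Segre embedding of $(\mathbb{P}^1)^n$ is disconnected for $n\geq 8$.
The same holds for the toric Hilbert scheme of the vertices of $\Delta(d,n)$ if $2\leq d\leq n-2$ and $\max(d,n-d)\geq 17$.
\end{corollary}

\begin{remark}
We do not claim that the thresholds are optimal.
Together with Pournin's theorem \cite{Pou13}, Theorem~\ref{thm:cube} decides the connectivity for all cubes except those of dimension $5$, $6$ and $7$.
For $d=1$ and $d=n-1$ the hypersimplex is a simplex, so Theorem~\ref{thm:hypersimplex} leaves only the finitely many cases with $2\leq d\leq 16$ and $2\leq n-d\leq 16$.
\end{remark}

\end{document}
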